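\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}

\title[Isospectral deformations of minimal tori.]{Minimal Lagrangian tori in $\mathbb{CP}^2$ have only isospectral deformations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C43, 53C38, 14D07, 14H70}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caX}{\mathcal{X}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

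\begin{document}
\begin{abstract}
I prove that the normalised spectral curve is constant in every continuous family of
minimal Lagrangian tori in $\CP^2$, and more generally of non-isotropic minimal tori in
$\CP^2$. Only countably many such curves occur, so the links of special Lagrangian torus
cones in $\C^3$ have only countably many conformal types. No genericity and no bound on
the genus are assumed. In particular, the parameter count which McIntosh expected to hold
generically is exact for every smooth spectral curve.
\end{abstract}

\maketitle

\section{Introduction.}

Special Lagrangian cones over tori are local models for singularities of special
Lagrangian 3-folds, and their deformations enter into the deformation theory of those
singularities \cite{Joy,Has}. Such a cone amounts to a minimal Lagrangian torus in $\CP^2$.
McIntosh \cite{McI03} classified these tori by spectral data $(X,\lambda,\caL,\mu)$: a real
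curve $X$ of genus $2p$, a function $\lambda$ of degree three, a line bundle $\caL$ and an
involution $\mu$. The data must satisfy a transcendental periodicity condition. There is a
real analytic map
\begin{equation}
\label{eq:period}
(X,\lambda,\mu)\mapsto W_X\in Gr_\R(2,\R^{p+2})
\end{equation}
between manifolds of dimension $2p$, and the plane $W_X$ has to be rational. Moving $\caL$
gives a $(p-2)$-dimensional family of tori, and McIntosh was led to expect that this is the
generic dimension of the moduli space. His theorem leaves open whether the curve itself can
move, that is, whether a fibre of \eqref{eq:period} over a rational plane can have positive
dimension.

The purpose of this article is to show that this never happens. The proof does not use
$\mu$, so it covers all non-isotropic minimal tori in $\CP^2$, and it allows singular
spectral curves. The result, Theorem \ref{th:main}, is that \emph{only countably many
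normalised spectral curves $(X,\lambda)$ arise from non-isotropic minimal tori in $\CP^2$,
and the normalised spectral curve is constant in every continuous family of such tori}. It
follows that the conformal type of the link of a special Lagrangian torus cone cannot be
deformed, and that the count $p-2$ is correct for every smooth spectral curve with $p\geq2$.

The closest earlier result is due to Carberry \& McIntosh \cite{CarM}. They showed that the
differential of \eqref{eq:period}, and of its non-Lagrangian counterpart, is invertible near
a certain rational nodal curve. This produces tori of every spectral genus, and the curves
so produced are isolated. It says nothing about tori at critical points of
\eqref{eq:period}, and Sard's theorem is of no help since the rational planes form a null
set. In neighbouring problems the spectral curve does move: for harmonic tori in $S^3$
\cite{Hit} there are two parameter families of spectral data \cite{CarO}. These are
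instances of the period preserving, or Whitham, deformations of Grinevich \& Schmidt
\cite{GriS}, which Carberry \& Schmidt \cite{CarS} used to prove a density theorem for
constant mean curvature tori.

I make no attempt to locate the critical points of \eqref{eq:period}. Instead I suppose
that there is an arc of periodic spectral data and study its Zariski closure $V$.
Section three concerns a residue $E$, which plays the role of the area. It is constant on
$V$ and satisfies a strict inequality at real points. Section four limits the ways in which
a spectral curve can move inside a fixed abelian variety. It uses a theorem of Voisin
\cite{Voi} and is in the spirit of Pirola's rigidity theorem for hyperelliptic curves
\cite{Pir}. In section five the Ax--Schanuel theorem of Bakker \& Tsimerman \cite{BakT}
shows that the periods on $V$ move in every direction which the monodromy allows. This use
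of functional transcendence follows the study of the Betti map in \cite{AndCZ} and of
abelian differentials in \cite{BakT}. A dimension count then contradicts the constancy of
$E$. Section six draws the conclusions for tori.

\smallskip\noindent
\textbf{Notation.} Tori are immersed, and families of them are continuous in the $C^\infty$
topology. Until section six dimensions are complex. For a vector space $H$ we write
$H^2=H\oplus H$, and endomorphisms of $H$ act on pairs componentwise.

\section{Preliminaries.}

\subsection{Covers and their cohomology.}

By a \emph{cover} we will mean a compact Riemann surface $X$ together with a function
$\lambda$, which has divisor $3P_0-3P_\infty$ and is unbranched over $1$, and a labelling
$O=\{O_1,O_2,O_3\}$ of $\lambda^{-1}(1)$. Near $P_0$ and $P_\infty$ we write
$\lambda=\zeta^3$. The term \emph{branch value} will exclude $0$ and $\infty$. The covers
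with given numbers of simple and of triple branch values form a smooth quasi-projective
variety $\caH$. It carries a universal family and has the branch values as local
coordinates. Replacing $\lambda$ by $\lambda/c$ defines a local flow on $\caH$, which we
call \emph{scaling}. In genus zero $\caH$ is finite, so in sections three to five we assume
that the genus is positive.

Put $H=H^1(X,\C)$ and $\hat H=H^1(X,O;\C)$, and let $W\cong\C^3/\C$ be the kernel of
$\hat H\to H$. The mixed Hodge structure on $\hat H$ has $F^0=\hat H$, while
$F^1\cong H^{1,0}$ is the space of holomorphic differentials. Over $\caH$ these spaces form
flat bundles, with connection $\nabla$, and $W$ is trivial. On $H$ we use
\[
\langle a,b\rangle=\frac{1}{2\pi i}\int_Xa\wedge b,\qquad (a,b)=\langle a,\bar b\rangle.
\]
The second form is a Hermitian inner product on $H^{0,1}$.

Let $D$ be the space of differentials without residues whose only poles are at most double
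poles at $P_0$ and $P_\infty$. Integration embeds $D$ in $\hat H$, because a function of
degree one or two cannot be constant on $O$. In this way $D$ is an algebraic subbundle of
$\hat H$ containing $F^1$, and $\dim D/F^1=2$.

We call $(X,\lambda,\Theta_1,\Theta_2)$ \emph{periodic data} when:
\begin{enumerate}
\item[(a)] the cover has no branch values on the unit circle, and has an antiholomorphic
involution $\rho$ over $\lambda\mapsto\bar\lambda^{-1}$ which fixes every point over that
circle;
\item[(b)] $\Theta_1,\Theta_2\in D$ give a basis of $D/F^1$, and
$\overline{\rho^*\Theta_j}=\Theta_j$;
\item[(c)] the classes of $\Theta_1,\Theta_2$ in $\hat H$ are rational.
\end{enumerate}

\subsection{The periodic data of a minimal torus.}
\label{sec:torus}

A minimal torus in $\CP^2$ is non-isotropic when its cubic Hopf differential is non-zero.
Every minimal Lagrangian torus has this property, since otherwise it would cover $\R\P^2$
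\cite[\S4]{McI03}. Write the torus as $\C/\Lambda$ with Hopf differential $dz^3$. The facts
in this subsection are standard; see \cite{BolPW,McI95} and \cite[\S4.1]{McI03}.

The Toda frame is $3\Lambda$-periodic. Its Maurer--Cartan form is the member $\zeta=1$ of a
family of flat connection forms
\[
\alpha_\zeta=\zeta U\,dz+\alpha_0-\zeta^{-1}U^\dagger d\bar z,\qquad U^3=I.
\]
There is a doubly periodic polynomial Killing field, skew-Hermitian for $|\zeta|=1$, with
leading term $\zeta^{3m+1}U$. Its characteristic polynomial depends only on
$\lambda=\zeta^3$, and the Riemann surface $X$ of its eigenvalues is a cover satisfying (a).
This is the normalisation of the spectral curve of \cite{McI95,McI03}, and we call
$(X,\lambda)$ the \emph{normalised spectral curve}.

For non-zero $\tau\in3\Lambda$ the holonomy of $\alpha_\zeta$ along $\tau$ commutes with the
Killing field. It therefore acts on the eigenlines by a holomorphic function
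$m_\tau:X\setminus\{P_0,P_\infty\}\to\C^*$, and
\[
m_\tau|_O=1,\qquad \overline{\rho^*m_\tau}=m_\tau^{-1},\qquad
\log m_\tau-\tau\zeta\ \text{ is holomorphic at }P_\infty.
\]
By the last property $m_\tau$ separates the three sheets, so the characteristic polynomial
of the holonomy determines $(X,\lambda)$. If $\tau_1,\tau_2$ generate $3\Lambda$, the
differentials $\Theta_j=(2\pi i)^{-1}d\log m_{\tau_j}$ complete $(X,\lambda)$ to periodic data.

\subsection{Three results from algebraic geometry.}

Let $V$ be a smooth irreducible quasi-projective variety with a morphism to $\caH$. Then
$\hat H$ is an admissible graded-polarisable variation of mixed Hodge structure on $V$.
Suppose that the Zariski closure $G$ of its monodromy group is connected, and let
$\fg\subset\End(\hat H)$ be the flat bundle of its Lie algebras.

\smallskip\noindent
\textbf{(A) Monodromy} \cite{Del,SteZ,And,CatDK}. The bundle $\fg$ is a rational
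subvariation of $\End(\hat H)$, and the $G$-invariants in $\hat H$ form a constant
subvariation. The image of $G$ in $GL(H)$ is semisimple, and the lifted period map of $H$
takes values in a single orbit of it. Outside a countable union of proper algebraic
subvarieties of $V$, every rational Hodge substructure of $H$ extends to a subvariation. We
call the points outside this union \emph{generic}.

\smallskip\noindent
\textbf{(B) Ax--Schanuel} \cite[Thm 1.3]{BakT}; see also \cite{BlaCFN}. Fix $x\in V$. Let
$\Sigma$ be the set of parallel transports $\hat H_y\to\hat H_x$, for $y\in V$. Then
$\Omega=G\cdot\Sigma$ is an algebraic $G$-torsor over $V$ with $\Sigma$ as a flat leaf. If
$Y\subset\Omega$ is an algebraic subvariety and a component $Y_0$ of $Y\cap\Sigma$ has
Zariski dense projection to $V$, then $\dim Y-\dim Y_0\geq\dim G$.

\smallskip\noindent
\textbf{(C) Rational equivalence} \cite[Thm 0.4(i)]{Voi}. Let $J$ be an abelian variety. A
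subvariety of its $k$-th symmetric product whose points are rationally equivalent
zero-cycles on $J$ has dimension at most $k-1$.

\section{The residue pairing.}

For $\Theta,\Theta'\in D$, with $\Theta=df$ locally, define
\[
E(\Theta,\Theta')=\Res_{P_\infty}f\Theta',\qquad E_0(\Theta,\Theta')=\Res_{P_0}f\Theta'.
\]
These forms are skew-symmetric and depend algebraically on the cover. Riemann's bilinear
relation says that $E+E_0=\langle\ ,\ \rangle$. The differential $\omega$ in the next proof
is the usual one of Whitham theory \cite{GriS,CarS}.

\begin{lem}
\label{lem:cons}
Let $\Theta,\Theta'$ be sections of $D$ over a one parameter family of covers. If both have
zero covariant derivative in $\hat H$ at $t=0$, then $E(\Theta,\Theta')$ and
$E_0(\Theta,\Theta')$ have zero derivative at $t=0$.
\end{lem}
\begin{proof}
Let $f,f'$ be the integrals of $\Theta,\Theta'$ from $O_1$, and let a dot denote the
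$t$-derivative at $t=0$ with $\lambda$ fixed. By hypothesis $\dot f$ and $\dot f'$ are
single valued meromorphic functions which vanish on $O$. Put
$\omega=\dot f\Theta'-\dot f'\Theta$.

At a ramification point over a branch value $\lambda_k$ the function
$\dot f+\dot\lambda_k\Theta/d\lambda$ is holomorphic, and likewise for $f'$. The poles
therefore cancel in $\omega$. At $P_0$ and $P_\infty$ the poles of $\omega$ have order at
most three. So the trace of $\omega$ on the $\lambda$-sphere has at most simple poles, at
$0$ and $\infty$, and is a constant multiple of $d\lambda/\lambda$. It vanishes at
$\lambda=1$, so it is zero, and $\omega$ has no residues. Finally,
\[
\Res_{P_\infty}\omega=\Res_{P_\infty}(\dot f\,df'+f\,d\dot f')=\dot E,
\]
and similarly at $P_0$.
\end{proof}

Whenever $\Theta_1,\Theta_2$ give a basis of $D/F^1$, their span has a second basis
$\Theta_+,\Theta_-$, in which $\Theta_+$ has a pole only at $P_\infty$ and $\Theta_-$ only
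at $P_0$. Let $v_\pm\in H$ be the classes of $\Theta_\pm$ and $u_\pm$ their $(0,1)$-parts.
For holomorphic $\gamma$,
\begin{equation}
\label{eq:eval}
E(\Theta_+,\gamma)=\langle u_+,\gamma\rangle,\quad
E_0(\Theta_-,\gamma)=\langle u_-,\gamma\rangle,\quad
E(\Theta_-,\gamma)=E_0(\Theta_+,\gamma)=0.
\end{equation}
Thus $u_+$ and $u_-$ are non-zero, and span the tangent lines to the Abel image of $X$ at
$P_\infty$ and $P_0$.

For periodic data we always take $\Theta_-=\overline{\rho^*\Theta_+}$. The classes of the
$\Theta_j$ are real and fixed by $\rho^*$. Hence $v_-=\bar v_+$, and
$\langle v_+,v_-\rangle=0$ because $\rho$ reverses orientation. In other words
\begin{equation}
\label{eq:real}
v_+=u_++\bar u_-,\qquad v_-=u_-+\bar u_+,\qquad \|u_+\|=\|u_-\|.
\end{equation}

\begin{lem}
\label{lem:pos}
For periodic data $E(\Theta_+,\Theta_-)$ is real, and
\[
E(\Theta_+,\Theta_-)>\|u_+\|^2+|(u_+,u_-)|.
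\]
\end{lem}
\begin{proof}
Away from the poles $\bar\Theta_--\Theta_+=d\psi$ for a single valued function $\psi$ with
$\psi(O_1)=0$. We have $\rho^*\psi=-\psi$, so $\psi$ vanishes on the boundary of
$X^+=\{|\lambda|\geq1\}$. Stokes' theorem for $\psi\Theta_-$ gives
\[
\frac{1}{2\pi i}\int_{X^+}\bar\Theta_-\wedge\Theta_-=E(\Theta_+,\Theta_-).
\]
For $|c|=1$ let $\beta$ be the $\rho$-invariant form equal to
$c\Theta_-+\bar c\bar\Theta_-$ on $X^+$. Off the poles it differs from
$c\Theta_-+\bar c\Theta_+$ by the differential of a continuous function, namely $\bar c\psi$
on $X^+$ and $-c\bar\psi$ on the other half. So $\beta$ is a closed $L^2$ form of class
$cv_-+\bar cv_+$. It is not harmonic, since $\Theta_-$ does not extend holomorphically to
$X$. Comparing it with the harmonic form in its class gives
\[
4E(\Theta_+,\Theta_-)=\frac{1}{2\pi}\int_X\beta\wedge*\beta>2\|cu_-+\bar cu_+\|^2.
\]
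Now maximise over $c$.
\end{proof}

\section{Covers in a fixed abelian variety.}

Consider an algebraic family of covers $X_y$ over a smooth irreducible variety $V'$,
together with an algebraic family of maps $q:X_y\to J$ to a fixed abelian variety, with
$q(P_\infty)=0$. Suppose that $q^*:H^1(J,\C)\to H$ is injective and that its image always
contains $u_+$. The line spanned by $u_+$ then defines a morphism
$[u_+]:V'\to\P H^{0,1}(J)$.

\begin{prop}
\label{prop:fixed}
(i) The map $[u_+]$ has rank at most one.\\
(ii) The ratios of the branch values are locally constant on each fibre of $[u_+]$.
\end{prop}
\begin{proof}
(i) The cycles $q_*\lambda^*(c)$, for $y\in V'$ and $c\in\P^1$, are all rationally
equivalent to $3\cdot\{0\}$. By (C) the curves $q(X_y)$ sweep out a set of dimension at most
two. Use $\langle\ ,\ \rangle$ to identify $H^{0,1}(J)$ with $T_0J$. By \eqref{eq:eval}, and
with a suitable scale for $u_+$, we have $q=\zeta^{-1}u_+(y)+O(\zeta^{-2})$ near $P_\infty$.
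So for large $\zeta$ the rank of $(y,\zeta)\mapsto q$ exceeds that of $[u_+]$.

(ii) We may assume that $V'$ is a curve on which $[u_+]$ is a constant $[u]$, and that the
branch values $\lambda_k$ are single valued on it. There is a unique $\ell\in D$ which is
holomorphic at $P_0$ and has class $q^*u$ in $H$, and it depends algebraically on $y$. Its
principal part is $a\,d\zeta$, where $a^3$ is a regular function on $V'$ without zeros. It
suffices to show that each $a^3\lambda_k$ is bounded near the punctures of $V'$, for then it
is constant.

Suppose this fails at a puncture $t=0$. Choose a branch value $\lambda_k$ of least order in
$t$, and replace $\lambda$ by $\lambda/\lambda_k$ (the points $O_i$ play no part here). Now
the branch values are bounded and one of them is identically $1$. After dividing $\ell$ by
$a\lambda_k^{1/3}$, its principal part is $d\zeta$ and its class is $\varepsilon(t)q^*u$,
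where $\varepsilon(t)\to0$.

By semistable reduction, after a base change the family extends to a smooth surface $\caX$
over the $t$-disc, with reduced nodal central fibre $X_0$, on which $\lambda$ is a morphism.
Where $|\lambda|$ is large the family is already a product with a $\zeta^{-1}$-disc, and we
leave that part unchanged. Since $\caX$ is smooth and $J$ is an abelian variety, the
rational map $q$ extends to $\caX$.

Let $m\geq0$ be least such that $\sigma=t^m\ell$ extends to a section of the relative
dualising sheaf twisted by $2P_\infty$. Near a node $x_1x_2=t$ write
$\sigma=\sum c_{ij}x_1^ix_2^j\,dx_1/x_1$. The vanishing cycle is contractible in $\caX$, so
the period of $\sigma$ around it is zero, and every $c_{ii}$ vanishes. Hence $\sigma$ is the
fibrewise differential of the holomorphic function
\[
\sum_{i\neq j}\frac{c_{ij}}{i-j}\,x_1^ix_2^j.
\]
It follows that the period of $\sigma$ around any loop in $X_0$, even one passing through
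nodes, is the limit of the periods around nearby loops in $X_t$. These are constant
multiples of $t^m\varepsilon(t)$, so the limit is zero. Thus $\sigma|_{X_0}=df$ for a single
valued function $f$ on $X_0$, with at most a simple pole at $P_\infty$ and no other pole.

If $m>0$ then $f$ has no pole, so $\sigma|_{X_0}=0$, contrary to the choice of $m$. So $m=0$
and $f$ maps the component $C_0\ni P_\infty$ isomorphically onto $\P^1$. On every other
component both $f$ and $\lambda$ are finite, hence constant. Therefore $\lambda$ is a cubic
polynomial in $f$ on the whole of $X_0$.

Suppose this polynomial takes the value $c$ at $k$ distinct points. Then
$\lambda^{-1}(c)\cap X_0$ is a union of $k$ disjoint closed sets, each meeting $C_0$. Choose
disjoint neighbourhoods of them in $\caX$. For small $t$ the part of $X_t$ in each of these
covers a small disc about $c$, so $X_t$ has at least $k$ points over $c$. Now $X_t$ has only
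one point over $0$, so the polynomial is the cube of a linear one. It then takes the value
$1$ at three distinct points, which is impossible because $1$ is a branch value of $X_t$.
\end{proof}

\section{Arcs of periodic data.}

The whole of this section is the proof of the following statement.

\begin{prop}
\label{prop:arc}
The cover $(X,\lambda)$ is constant along any real analytic arc of periodic data over $\caH$.
\end{prop}

\subsection{The Zariski closure of an arc.}

Suppose that $B$ is such an arc with non-constant image in $\caH$, and let $V$ be its
Zariski closure in the total space of $D^2$. Then $V$ is irreducible, and a proper
subvariety contains only countably many points of $B$. We will freely replace $V$ by a
Zariski open subset or a connected finite \'etale cover, and $B$ by a subarc. So we may
assume that $V$ is smooth, that $G$ is connected, that $\Theta_1,\Theta_2$ everywhere give a
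basis of $D/F^1$, and that the finitely many algebraic bundle maps used below have constant
rank. All but countably many points of $B$ are generic.

Let $\hat v\in\hat H^2$ be the pair of classes of $\Theta_1,\Theta_2$, and $v=(v_1,v_2)$ its
image in $H^2$. Along $B$ the pair $\hat v$ is rational, hence parallel. By Lemma
\ref{lem:cons} the algebraic function $E(\Theta_1,\Theta_2)$ is constant on $B$, and
therefore on $V$.

\begin{lem}
\label{lem:AS}
After shrinking $V$:\\
(i) in a local flat trivialisation $\hat v$ stays in one $G$-orbit, and
$\nabla\hat v:TV\to\hat H^2$ has image $\fg\hat v$ and non-zero kernel;\\
(ii) every $\Psi\in D^2\cap\fg\hat v$ satisfies $E(\Psi_1,\Theta_2)+E(\Theta_1,\Psi_2)=0$.
\end{lem}
\begin{proof}
Take $x\in B$, and let $Y\subset\Omega$ consist of the maps which send $\hat v(y)$ to
$\hat v(x)$. Its projection to $V$ is constructible and contains $B$, so we may assume it is
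all of $V$. This gives the first assertion. It also shows that the image of $\nabla\hat v$
lies in $\fg\hat v$, and that
\[
\dim Y=\dim V+\dim G-\dim\fg\hat v.
\]
The kernel of $\nabla\hat v$ has constant dimension $k$, and $k\geq1$ since it contains the
tangent to $B$. The component of $Y\cap\Sigma$ through the identity has dimension $k$, and
its projection contains a subarc of $B$. By (B) we have $\dim V-k\geq\dim\fg\hat v$, which
proves (i).

For (ii) choose $\delta\in TV$ with $\nabla_\delta\hat v=\Psi$. We may also regard $\Psi$ as
a vertical tangent vector to the total space of $D^2$, and then
$\nabla_{\delta-\Psi}\hat v=0$. By Lemma \ref{lem:cons} the derivative of
$E(\Theta_1,\Theta_2)$ along $\Psi$ equals its derivative along $\delta$, which is zero.
\end{proof}

The identity in (ii) is unaffected by a linear change of the pairs, so we may use it with
the indices $+,-$ in place of $1,2$.

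\subsection{The monodromy algebra.}

Let $H_1\subset H$ be the smallest rational subvariation which contains $v_1,v_2$ along $B$.
By Lemma \ref{lem:AS}(i) it contains $v_1,v_2$, and hence $u_\pm$, at every point of $V$. By
(A), at a generic point of $B$ no smaller rational Hodge substructure contains $v_1$ and
$v_2$.

The image $\fh$ of $\fg$ in $\End(H_1)$ is semisimple, preserves $\langle\ ,\ \rangle$, and
has a Hodge decomposition
\[
\fh=\fp^+\oplus\fk\oplus\fp^-.
\]
Here $\fk$ preserves types, $\fp^-$ maps $H_1^{1,0}$ to $H_1^{0,1}$ and kills $H_1^{0,1}$,
and $\fp^+=\overline{\fp^-}$. For $\theta\in\fp^-$ the element $[\theta,\bar\theta]\in\fk$
acts on $H_1^{0,1}$ as $\theta\bar\theta$, and
\begin{equation}
\label{eq:semidef}
(\theta\bar\theta w,w)=\|\theta\bar w\|^2,\qquad w\in H_1^{0,1}.
\end{equation}

The variation $H_1$ is the first cohomology of a family of polarised quotients of the
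Jacobians, and we may assume that this family has a level structure. By (A) the derivative
of its classifying morphism is a map $TV\to\fp^-$, $\delta\mapsto\theta_\delta$. If this
vanishes on the tangent to $B$ at all generic points, then the family is constant over $B$,
hence over $V$, and so $\fh=0$. Let $T'\subset TV$ be the kernel of
$\delta\mapsto\theta_\delta$. It is tangent to the fibres of the classifying morphism, and
Proposition \ref{prop:fixed} applies to the components of these fibres.

At points of $B$ we write $u=(u_+;u_-)$ and $u^*=(\bar u_-;\bar u_+)$, using a semicolon to
distinguish pairs from inner products. By \eqref{eq:real}, $(v_+;v_-)=u+u^*$. The passage
from (i) to (iii) in the next lemma is the argument for stabilisers of minimal vectors
\cite{KemN}.

\begin{lem}
\label{lem:min}
(i) At every point of $V$, $\langle u_+,\xi u_-\rangle=0$ for all $\xi\in\fp^+$.\\
(ii) On $B$ the space $\fp^-u^*$ is orthogonal to $\fk u$, to $(u_+;0)$ and to $(0;u_-)$.\\
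(iii) At generic points of $B$ the map $\xi\mapsto\xi v$ is injective on $\fh$.\\
(iv) If the lines $\C v_\pm$ are parallel along $B$ then $\fh=0$.
\end{lem}
\begin{proof}
(i) Morphisms of mixed Hodge structures are strict, so $\xi$ lifts to $F^1\fg$. The lift
maps $\hat H$ into $F^1\subset D$. Apply Lemma \ref{lem:AS}(ii) to $\Psi=\xi\hat v$ and use
\eqref{eq:eval}.

(ii) For $\eta\in\fk$ and $\theta\in\fp^-$ we have
\[
(\eta u,\theta u^*)=\langle\eta u_+,\bar\theta u_-\rangle+\langle\eta u_-,\bar\theta u_+\rangle
=\langle u_+,[\bar\theta,\eta]u_-\rangle=0
\]
by (i). The other two inner products both equal $\langle u_+,\bar\theta u_-\rangle=0$.

(iii) The annihilator $\mathfrak{s}\subset\fh$ of $v$ is rational. Let
$\xi=\xi^++\eta+\theta$ be the Hodge decomposition of an element of $\mathfrak{s}$. Taking
$(0,1)$-parts gives $\eta u+\theta u^*=0$, so $\theta u^*=0$ by (ii), and
$\theta\in\mathfrak{s}$. The same argument for $\bar\xi$ gives $\xi^+\in\mathfrak{s}$. So
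$\mathfrak{s}$ is a Hodge substructure. The common kernel of its elements is then a rational
Hodge substructure containing $v_1,v_2$, and must be all of $H_1$.

(iv) Scale $v_\pm$ to be parallel along $B$. By (i), $\langle v_+,\xi v_-\rangle=0$ for every
section $\xi$ of $\fp^+$. Let $\kappa$ be tangent to $B$ at a generic point and put
$\theta=\theta_\kappa$, so that $\nabla_\kappa\xi\equiv[\theta,\xi]$ modulo $\fp^+$.
Differentiating with $\xi=\bar\theta$ at that point, and using \eqref{eq:semidef}, we find
\[
0=\langle v_+,[\theta,\bar\theta]v_-\rangle=-\|\theta u^*\|^2.
\]
By (iii), $\theta_\kappa=0$ at every generic point of $B$, so $\fh=0$.
\end{proof}

We can now dispose of the case in which $P_0+P_\infty$ moves in a pencil.

\begin{lem}
\label{lem:indep}
After shrinking $V$, the vectors $u_+,u_-$ are everywhere independent.
\end{lem}
\begin{proof}
Otherwise they are dependent throughout $V$. By \eqref{eq:real}, $v_+$ and $v_-$ are then
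dependent along $B$, and after a rational change of the pair $\Theta_1,\Theta_2$ we have
$v_1=0$. The line $\C v_\pm=\C v_2$ is parallel along $B$, so $\fh=0$. Hence $H_1$ and $v_2$
are constant on $V$, and so is the line $\C u_+=\C v_2^{0,1}$. By Proposition
\ref{prop:fixed}(ii) the covers along $B$ have the form $(X,\lambda/c(t))$, with $X$ and
$\lambda$ fixed and $c$ non-constant.

The exact differentials in $D$ form a line $\C\,dh$. Thus $\Theta_1(t)=b(t)\,dh$ and
$\Theta_2(t)-\Theta_2(0)\in\C\,dh$. The number $E(\Theta_1,\Theta_2)$ is constant, and is
non-zero by Lemma \ref{lem:pos}, so $b$ is constant. Therefore the differences
$h(O_i)-h(O_j)$ stay constant as the fibre $O=\lambda^{-1}(c(t))$ moves. This means that
$dh/d\lambda$ agrees on the three sheets, so $dh$ is pulled back from the $\lambda$-sphere.
But $dh$ has a pole of order exactly two at $P_\infty$, and no pullback does.
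\end{proof}

\subsection{A dimension count.}

Along $B$ we have $\Theta_j=a_j\Theta_++\bar a_j\Theta_-$ with $a_j\neq0$. If $\fh\neq0$
then $a_2/a_1$ is not constant, by Lemma \ref{lem:min}(iv). Fix a generic point of $B$,
chosen when $\fh\neq0$ so that $a_2/a_1$ has non-zero derivative there. From now on we work
at this point, and write pairs with respect to $\Theta_+,\Theta_-$.

Let $S$ be the plane spanned by $u_+$ and $u_-$. Taking $(0,1)$-parts identifies $D/F^1$
with $S$. Define
\[
\caA=\{A\in\End(S):Au=\Psi^{0,1}\text{ for some }\Psi\in D^2\cap\fg\hat v\}.
\]
Since $(\fh v)^{0,1}=\fk u\oplus\fp^-u^*$, we have
\begin{equation}
\label{eq:incl}
\caA u\subset\fk u\oplus\fp^-u^*.
\end{equation}
We will use four integers. Put $n=\dim\fk u$ and $r=\dim(\fg\hat v\cap W^2)$. Let $e$ be the
rank of the derivative of $[u_+]$ on $T'$, so that $e\leq1$ by Proposition
\ref{prop:fixed}(i). Finally, put $s=1$ if the scaling field is tangent to the image of $V$
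in $\caH$, and $s=0$ otherwise. By our constant rank convention $e$ and $s$ are the same at
all points of $V$.

\begin{lem}
\label{lem:count}
(i) Every $A\in\caA$ satisfies
\begin{equation}
\label{eq:hyp}
E(\Theta_+,\Theta_-)\,\tr A=(Au_+,u_+)+(Au_-,u_-).
\end{equation}
No non-zero positive semi-definite operator satisfies this equation. In particular
$\dim\caA\leq3$.\\
(ii) $\dim\caA\geq n+r+1-e-s$.\\
(iii) If $s=1$ then $r\geq2$.
\end{lem}
\begin{proof}
(i) Let $\Psi=\xi\hat v$, where $\xi$ acts on $H_1$ as $\xi^++\eta+\theta$. Then
$Au=\eta u+\theta u^*$, so $(Au_+,u_+)=(\eta u_+,u_+)$ by Lemma \ref{lem:min}(ii).
Identifying $S$ with the span of $\Theta_\pm$, we can write
$\Psi_\pm=A\Theta_\pm+\gamma_\pm$ with $\gamma_\pm$ holomorphic. Lemma \ref{lem:AS}(ii) and
\eqref{eq:eval} give
\[
E(\Theta_+,\Theta_-)\,\tr A+\langle u_+,\gamma_-\rangle=0.
\]
If $Au_-=au_++bu_-$, then comparing $(1,0)$-parts gives
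$\gamma_-=\eta\bar u_++\xi^+u_--a\bar u_--b\bar u_+$. By Lemma \ref{lem:min}(i) and
\eqref{eq:real},
\[
\langle u_+,\gamma_-\rangle=-(\eta u_+,u_+)-a(u_+,u_-)-b\|u_-\|^2=-(Au_+,u_+)-(Au_-,u_-).
\]
This proves \eqref{eq:hyp}. That equation says $\tr(AM)=0$, where
\[
M=E(\Theta_+,\Theta_-)I-(\,\cdot\,,u_+)u_+-(\,\cdot\,,u_-)u_-.
\]
The operator $M$ is Hermitian, with eigenvalues
$E(\Theta_+,\Theta_-)-\|u_+\|^2\pm|(u_+,u_-)|$. These are positive by Lemma \ref{lem:pos}.

(ii) By Lemma \ref{lem:min}(iii), $\dim\fg\hat v=\dim\fh+r$. So Lemma \ref{lem:AS}(i) gives
$\dim V\geq\dim\fh+r+1$. The codimension of $T'$ in $TV$ is at most $\dim\fp^-$. Let
$T''\subset T'$ be the kernel of $TV\to T\caH$. By Proposition \ref{prop:fixed}(ii), a vector
in $T'$ which does not move $[u_+]$ maps to a multiple of the scaling field. So $T''$ has
codimension at most $e+s$ in $T'$. Since $T''\subset D^2\cap\fg\hat v$, we obtain
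\[
\dim(D^2\cap\fg\hat v)\geq\dim\fh+r+1-\dim\fp^--e-s.
\]
The kernel of $D^2\cap\fg\hat v\to\caA$ consists of pairs of holomorphic differentials. It
therefore embeds in the kernel of $\fh v\to\fk u\oplus\fp^-u^*$, which has dimension
$\dim\fh-n-\dim\fp^-$ by Lemma \ref{lem:min}(ii) and (iii). Subtracting gives the result.

(iii) Let $Z$ be the smooth locus of the closure of the image of $V$ in $\caH$. We may
assume $V$ maps into $Z$. The image of $\pi_1(V)$ has finite index in $\pi_1(Z)$, so the
monodromy algebra of $Z$ is also $\fg$. If $s=1$ then scaling preserves $Z$.

Let $\tilde X$ be the Galois closure of $\lambda$, with its three projections
$\phi_i:\tilde X\to X$. A loop $\beta$ in $\tilde X$ which avoids the fibres over
$0,\infty$ and the branch values moves the labelled fibre $O$, and so gives a loop in the
scaling orbit. Its monodromy is $I+N_\beta$, where $N_\beta:H\to W$ sends $w$ to the triple
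$\int_\beta\phi_i^*w$. This monodromy is unipotent, so $N_\beta\in\fg$ and
$N_\beta v\in\fg\hat v\cap W^2$.

If $r\leq1$, there is therefore a non-trivial combination $w$ of $v_1,v_2$ with
$\int_\beta(\phi_1^*w-\phi_2^*w)=0$ for all $\beta$, that is, $\phi_1^*w=\phi_2^*w$. The
Galois group contains a 3-cycle, so all three classes $\phi_i^*w$ agree. Their sum comes
from $\P^1$ and is zero. Thus $w=0$, contrary to Lemma \ref{lem:indep}.
\end{proof}

These inequalities will force $n\leq2$, and then $\fh$ is very restricted.

\begin{lem}
\label{lem:small}
We have $n=0$ if and only if $\fh=0$. If $n\leq2$ then $\dim\fk=\dim\fp^-=n$. Moreover
$\fp^-$ has a basis $\theta_i$ for which the operators $\pi_i=\theta_i\bar\theta_i$ on
$H_1^{0,1}$ are orthogonal projections with mutually orthogonal images, and these span the
action of $\fk$.
\end{lem}
\begin{proof}
Suppose $\fh\neq0$. Then there is a non-zero $\theta\in\fp^-$, and
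$([\theta,\bar\theta]u,u)=\|\theta u^*\|^2>0$, so $n\geq1$. The real form $\fk_\R$ acts by
skew-Hermitian operators. By Lemma \ref{lem:min}(iii) it embeds in the real hyperplane
$\mathrm{Re}(\,\cdot\,,u)=0$ of $\fk u$. So $\dim\fk\leq2n-1$, which is at most $3$ if
$n\leq2$.

Now $\fk$ is reductive, and its centre contains the non-zero element which defines the
grading of $\fh$. Being of dimension at most three, $\fk$ is therefore abelian. Its weights
are imaginary on $\fk_\R$, so $\fk$ itself embeds in $\fk u$ and $\dim\fk=n$. Further, $\fk$
is a Cartan subalgebra for which every root has degree $\pm1$. No sum of two roots is a root,
so $\fh$ is a sum of $n$ copies of $\mathfrak{sl}_2$.

Take the $\theta_i$ to be root vectors. Then
$2\theta_i\bar\theta_i\theta_i=[[\theta_i,\bar\theta_i],\theta_i]$ is a multiple of
$\theta_i$, so by \eqref{eq:semidef} we can scale $\theta_i$ to make $\pi_i$ an orthogonal
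projection. When $n=2$ we have $\pi_1\pi_2=0$, because $\bar\theta_1$ commutes with
$\theta_2$ and $\theta_1\theta_2=0$.
\end{proof}

\subsection{The case $r>0$.}

Here $r-s\geq1$, and Lemma \ref{lem:count} gives
\[
3\geq\dim\caA\geq n+2-e\geq n+1.
\]
So $n\leq2$, and the right hand side of \eqref{eq:incl} has dimension $2n$. This excludes
$n=0$. If $n=1$ then \eqref{eq:incl} is an equality. In that case $\pi_1$ restricts to a
non-zero positive semi-definite element of $\caA$, contrary to Lemma \ref{lem:count}(i).

There remains $n=2$. Then $e=1$ and $\caA$ is the whole hyperplane \eqref{eq:hyp}, which
contains the operator $u_\pm\mapsto\pm u_\pm$. By \eqref{eq:incl} and Lemma
\ref{lem:min}(ii), some $\eta=c_1\pi_1+c_2\pi_2$ satisfies $\eta u_\pm=\pm u_\pm$. After
renumbering, this forces $\pi_1u_+=u_+$ and $\pi_2u_-=u_-$. Thus $u$ lies in $\fk u$ but not
in $\caA u$, and by dimension
\[
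\fk u\oplus\fp^-u^*=S^2.
\]
In particular $\theta_2\bar u_-$ lies in $S\cap\im\,\pi_2=\C u_-$. It is non-zero by
\eqref{eq:semidef}, so $\langle u_-,\bar\theta_2u_-\rangle\neq0$. On the other hand
\eqref{eq:semidef} gives $\bar\theta_2u_+=0$.

Let $\delta\in T'$. Since $\nabla_\delta v\in\fh v$, the derivatives of $u_\pm$ along
$\delta$ lie in $S$, say $\delta u_+=au_++bu_-$. On the fibre of the classifying morphism
$\fp^+$ is constant, so $\langle u_+,\bar\theta_2u_-\rangle=0$ holds identically there.
Differentiating gives $b\langle u_-,\bar\theta_2u_-\rangle=0$. Hence $b=0$ for every
$\delta$, and $e=0$. This is a contradiction.

\subsection{The case $r=0$.}

Now $s=0$, and Lemma \ref{lem:count}(ii) reads
\begin{equation}
\label{eq:r0}
\dim\caA\geq n+1-e.
\end{equation}
Let $\hat H_1\subset\hat H$ be the preimage of $H_1$. The kernel of $\fg\to\fh$ acts on
$\hat H_1$ through a rational Hodge substructure of $\Hom(H_1,W)$. This annihilates $v$,
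because $r=0$, and so it is zero by the minimality of $H_1$. Therefore $\fg$ acts on
$\hat H_1$ through the semisimple algebra $\fh$, and we have a direct sum of variations
\[
\hat H_1=K\oplus N,\qquad N=\fh\hat H_1.
\]
The invariant part $K$ is constant and contains $W$, while $N$ maps injectively to $H_1$.
Considering the two summands separately shows:

\smallskip\noindent
$(*)$ \emph{If $\gamma\in H_1^{1,0}$ and $\theta_\delta\gamma=0$, then $\gamma$ extends to a
family of holomorphic differentials in $H_1^{1,0}$ with $\nabla_\delta\gamma=0$ in $\hat H$.}

\smallskip\noindent
This has the following consequence.

\smallskip\noindent
$(**)$ \emph{If some non-zero real combination $\Theta$ of $\Theta_1,\Theta_2$ satisfies
$\fg\Theta\subset D$, then $e=0$.}

\smallskip\noindent
Indeed, let $\delta\in T'$. Since $\nabla_\delta\Theta\in\fg\Theta\subset D$, we can alter
the section $\Theta$ of $D$, keeping its value at our point, so that
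$\nabla_\delta\Theta=0$. By \eqref{eq:eval}, $E(\Theta,\gamma)=\langle au_+,\gamma\rangle$
for a function $a$. It is non-zero at our point, because a real combination has both poles.
Lemma \ref{lem:cons} and $(*)$, applied to every $\gamma\in H_1^{1,0}$, show that $au_+$ has
zero derivative along $\delta$. This proves $(**)$.

If $\fh=0$ then $\fg\hat v=0$. So $\caA=0$ and $e=0$, contrary to \eqref{eq:r0}.

Suppose then that $\fh\neq0$. Let $\kappa$ be tangent to $B$ and put $\theta=\theta_\kappa$.
Take $\gamma\in H_1^{1,0}$ with $\theta\gamma=0$, and extend it by $(*)$. By Lemma
\ref{lem:cons} the two functions $E(\Theta_j,\gamma)=a_j\langle u_+,\gamma\rangle$ have zero
derivative along $\kappa$. Since $a_2/a_1$ has non-zero derivative, we must have
$\langle u_+,\gamma\rangle=0$. Using $E_0$ we find in the same way that
$\langle u_-,\gamma\rangle=0$. The form $\langle\theta\gamma,\gamma'\rangle$ is symmetric,
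so this says that
\[
S\subset\im\,\theta.
\]
Repeated brackets with $[\theta,\bar\theta]$ show that $\theta(\bar\theta\theta)^m\in\fp^-$
for all $m\geq0$. Bracketing with $\bar\theta$, we see that every positive power of
$\theta\bar\theta$ is the action on $H_1^{0,1}$ of an element of $\fk$. The orthogonal
projection onto $\im\,\theta$ is a linear combination of these powers. Hence some
$\eta\in\fk$ satisfies $\eta u=u$.

The classes $v_j$ lie in $S\oplus\bar S\subset\fh H_1$, so $\hat v_j\in W\oplus N$. Let $L$
be the space of combinations of $\Theta_1,\Theta_2$ which lie in $N$. It is spanned by
rational combinations. Let $S_0\subset S$ be its image. Since $W\cap F^1=0$, an element of
$N$ belongs to $D$ if and only if its $(0,1)$-part belongs to $S_0$. Therefore
\[
\caA=\{A\in\Hom(S,S_0):Au\in\fk u\oplus\fp^-u^*\}.
\]
If $S_0=S$ then $\eta u=u$ gives $I\in\caA$, which Lemma \ref{lem:count}(i) forbids. If
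$S_0$ is a line, the same lemma excludes the orthogonal projection onto it. So in any event
$\dim\caA\leq1$. By \eqref{eq:r0} we must have $n=e=\dim\caA=1$, and $S_0$ is a line.

Let $A$ span $\caA$. By Lemma \ref{lem:small} the space $(\fh v)^{0,1}$ is two dimensional,
so it is spanned by $u$ and $Au$. Both $I$ and $A$ preserve $S_0$. Hence, if $\Theta$ is a
real combination spanning $L$, every element of $\fg\Theta\subset N$ has its $(0,1)$-part in
$S_0$. Thus $\fg\Theta\subset D$, and $e=0$ by $(**)$. This last contradiction completes the
proof of Proposition \ref{prop:arc}.\qed

\section{The moduli of minimal tori.}

\begin{theor}
\label{th:main}
(i) Up to isomorphism, only countably many pairs $(X,\lambda)$ are normalised spectral
curves of non-isotropic minimal tori in $\CP^2$, and only countably many lattices $\Lambda$
occur.\\
(ii) In any continuous family $\varphi_t$, $t\in[0,1]$, of non-isotropic minimal tori in
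$\CP^2$, the normalised spectral curve and the lattice are constant.

In particular both statements hold for minimal Lagrangian tori.
\end{theor}
\begin{proof}
There are countably many varieties $\caH$, and each is covered by countably many open balls
over which $\hat H$ is trivial. Fix such a ball and a rational pair $\hat v\in\hat H^2$, and
consider the set of points at which $\hat v$ defines periodic data.

The condition $\hat v\in D^2$ is complex analytic. The conditions that there be no branch
value on the unit circle, and that $\hat v$ give a basis of $D/F^1$, are open. Given these,
the reality conditions say that the data are fixed by the antiholomorphic involution
\[
(X,\lambda,O_i,\Theta_j)\mapsto(\bar X,\bar\lambda^{-1},O_i,\bar\Theta_j).
\]
Indeed, a lift $\rho$ of $\lambda\mapsto\bar\lambda^{-1}$ which fixes each $O_i$ fixes every
point over the unit circle. So our set is locally a real analytic set. By Proposition
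\ref{prop:arc} it contains no non-constant analytic arc, so it is discrete.

Hence there are only countably many periodic data. By \S\ref{sec:torus} every torus gives
such data, and the principal parts of $\Theta_1,\Theta_2$ determine $\Lambda$ up to a cube
root of unity. This proves (i).

In a continuous family the coordinate $z$, the generators $\tau_j$ and the forms
$\alpha_\zeta$ can be chosen continuously in $t$. For fixed $\zeta$, the characteristic
polynomial of the holonomy along $\tau_1$ is then continuous in $t$. It is determined by the
periodic data, since $m_{\tau_1}=\exp(2\pi i\int_{O_1}\Theta_1)$. So it takes countably many
values and must be constant, and the same is true of the $\tau_j$. These polynomials
determine $(X,\lambda)$, which proves (ii).
\end{proof}

\begin{cor}
(i) The links of special Lagrangian torus cones in $\C^3$ have only countably many conformal
types, and the conformal type is constant in any continuous family.\\
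(ii) For every $p$, the fibre of \eqref{eq:period} over every rational plane is discrete.\\
(iii) For every $p\geq2$, the congruence classes of minimal Lagrangian tori with smooth
spectral curve of genus $2p$ form countably many families. Each has real dimension exactly
$p-2$ and is obtained by varying $\caL$ alone. Every continuous path of such tori stays in
one family.
\end{cor}
\begin{proof}
The link of such a cone projects, by a local isometry, to a minimal Lagrangian torus, which
gives (i). By \cite[Thm 1]{McI03} every point of a rational fibre of \eqref{eq:period} is
the spectral curve of a torus. The fibre is thus a countable real analytic set, which gives
(ii). For (iii), take one family for each choice of $(X,\lambda,\mu)$ and $\Lambda$. The
involution $\mu$ is determined by $(X,\lambda)$, since it acts as $\zeta\mapsto-\zeta$ near
$P_0$. By \cite[\S4.2]{McI03} the tori with these data are obtained by moving $\caL$ in a
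real torus of dimension $p$, and changing the base point accounts for two of these
dimensions. Now apply Theorem \ref{th:main}.
\end{proof}

By \cite{CarM} there are infinitely many of these families for every $p\geq2$. In the same
way, the $(g-2)$-dimensional families of minimal tori with smooth spectral curve of genus
$g>2$ described in \cite{CarM} account for all deformations through tori with smooth
spectral curve.

\smallskip\noindent
\textit{Remark.} When the spectral curve is singular, Theorem \ref{th:main} fixes its
normalisation. I have not determined which singular curves occur, or the dimension of the
corresponding families. The theorem also concerns actual deformations and not infinitesimal
ones, so it does not assert that every Jacobi field of a torus cone is integrable.

\end{document}
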